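\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Complexity of Approximating Dominating Set in Tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{dominating set} of a tournament is a set $S$ of vertices such that every vertex outside $S$ is beaten by a member of $S$. In an $N$-vertex tournament, the greedy algorithm finds a dominating set of size at most $\log_2(N+1)$. Together with exhaustive search, this gives a $\rho$-approximation of the minimum dominating set in time $N^{O(1+(\log N)/\rho)}$. We show that these simple algorithms are essentially optimal, and we identify the exact complexity assumption behind the logarithmic ratio. Specifically, we prove the following results:
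\begin{itemize}
\item It is W[1]-hard, under randomized reductions, to distinguish a tournament that has a dominating set of size $k$ from one in which every dominating set has more than $\log_2 N-2\log_2\log_2 N-1$ vertices. The latter is, up to an additive constant, the bound of Erd\H{o}s for a uniformly random tournament.
\item A randomized polynomial-time $o(\log N)$-approximation algorithm exists \emph{if and only if} $k$-{\sc Clique} has a randomized fixed-parameter algorithm.
\item Assuming that {\sc 3SAT} on $m$ clauses requires time $2^{m^{1-o(1)}}$, the time needed for a $(\log N)^{\alpha}$-approximation is $N^{(\log N)^{1-\alpha\pm o(1)}}$, for every constant $0\le\alpha<1$.
\end{itemize}
The first two results do not use the PCP Theorem.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A number of natural optimization problems can be solved exactly in quasi-polynomial time, and yet are not known to admit good polynomial-time approximation algorithms. The theory of NP-hardness has little to say about them, since an NP-hardness proof would give a quasi-polynomial time algorithm for {\sc 3SAT}. Lower bounds for such problems have instead come from sub-exponential time reductions, as in the cases of free games~\cite{AIM14}, best Nash equilibrium~\cite{BKW15} and VC dimension~\cite{MR17}, or from parameterized complexity.

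One of the oldest problems of this kind is to find a minimum dominating set in a tournament.

\begin{definition}[{\sc Tournament Dominating Set}]
A \emph{tournament} $T$ is a directed graph with exactly one arc between any two distinct vertices. We say that $u$ \emph{beats} $v$ if the arc goes from $u$ to $v$. A set $S$ \emph{dominates} a vertex $v$ if $v\in S$ or some member of $S$ beats $v$, and $S$ is a \emph{dominating set} if it dominates every vertex. The goal is to find a dominating set of minimum size. This size is denoted by $\gamma(T)$.
\end{definition}

The extremal behavior of $\gamma$ has been understood quite well since the 1960s. Let $N$ be the number of vertices; all logarithms are in base two. Every tournament has a vertex that beats at least half of the others. Repeatedly taking such a vertex in the undominated part at least halves the quantity $r+1$, where $r$ is the number of undominated vertices. This greedy algorithm therefore finds a dominating set of size at most $\log(N+1)$. Answering a question of Sch\"utte, Erd\H{o}s~\cite{Erd63} showed that a random tournament has $\gamma\ge\log N-2\log\log N-O(1)$. Szekeres and Szekeres~\cite{SS65} showed that $\gamma\le\log N-\log\log N+O(1)$ always holds.

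It follows that exhaustive search solves the problem in time $N^{O(\log N)}$. Megiddo and Vishkin~\cite{MV88} initiated the study of its complexity, and related it to satisfiability with $O(\log^2N)$ variables. Papadimitriou and Yannakakis~\cite{PY96} proved it complete for their class LOGSNP, and Downey and Fellows~\cite{DF95} proved it W[2]-complete when parameterized by $\gamma$.

As for approximation, the greedy algorithm has ratio $\log(N+1)$. More generally, one can try all sets of size at most $\log(N+1)/\rho$, and return the greedy solution if none of them is dominating. This gives
\begin{equation}\label{eq:upper}
\text{a $\rho$-approximation in time } N^{O(1+(\log N)/\rho)}.
\end{equation}
In particular, the ratio $\varepsilon\log N$ is achievable in polynomial time for every constant $\varepsilon>0$. It is natural to ask whether any algorithm can do better than~\eqref{eq:upper}.

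The closest earlier results concern parameterized {\sc Set Cover}. After Chen and Lin~\cite{CL19} ruled out constant ratios, and Chalermsook et al.~\cite{CCK17} ruled out all ratios depending only on the optimum $k$ under a stronger assumption, Karthik, Laekhanukit and Manurangsi~\cite{KLM19} proved that the ratio $(\log N)^{1/\poly(k)}$ is W[1]-hard. Lin~\cite{Lin19} gave a simpler reduction with a better exponent, and Lin et al.~\cite{LRSW23} proved W[2]-hardness for constant ratios. These results transfer to tournaments through the standard gadget recalled in Lemma~\ref{lem:gadget}, and they rule out constant-factor approximation. However, $k$ must tend to infinity in order to exclude every polynomial running time, and then the exponent of $\log N$ tends to zero. Hence they do not exclude the ratio $(\log N)^{\alpha}$ for any fixed $\alpha>0$.

Our first result shows that the greedy algorithm is optimal up to an additive $O(\log\log N)$ term, even on tournaments that have a dominating set of bounded size.

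\begin{theorem}[Informal; see Theorem~\ref{thm:reduction} and Corollary~\ref{cor:hard}]\label{thm:intro-gap}
It is W[1]-hard, under randomized reductions and with parameter $k$, to distinguish
\[
\gamma(T)\le k\qquad\text{from}\qquad\gamma(T)>\log N-2\log\log N-1.
\]
\end{theorem}

The reduction starts from $k$-{\sc Clique}. To reach a bound of order $\log N$, we need to certify that a subgraph with $O(\log N)$ edges has no $k$-clique, using a number of bits per edge that depends only on $k$. We first delete edges at random, so that every small subgraph has bounded degeneracy. It then suffices for each vertex to record the adjacencies among its few out-neighbors. The vertices of the tournament that are hard to dominate are random certificates of this form.

\subsection*{An Equivalence with Parameterized Clique}

Since the exact problem is W[2]-complete, one might expect that Theorem~\ref{thm:intro-gap} starts from an unnecessarily strong assumption. We show that the assumption is in fact necessary.

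\begin{theorem}[Informal; see Corollary~\ref{cor:hard} and Theorem~\ref{thm:alg}]\label{thm:intro-equiv}
{\sc Tournament Dominating Set} has a randomized polynomial-time $o(\log N)$-approximation algorithm if and only if $k$-{\sc Clique} has a randomized fixed-parameter algorithm.
\end{theorem}

Thus, the randomized version of the question whether $\mathrm{FPT}=\mathrm{W[1]}$ is the same as a question about polynomial-time approximation in which no parameter appears.

\subsection*{Trade-off between Running Time and Approximation Ratio}

Theorem~\ref{thm:intro-equiv} concerns the polynomial-time end of~\eqref{eq:upper}. For the rest of the range, we need a quantitative assumption. In view of the recent refutation of the Exponential Time Hypothesis (see~\cite{MIT26}), we use the weaker Almost-ETH~\cite{Man26}, which states that {\sc 3SAT} on $m$ clauses requires time $2^{m^{1-o(1)}}$.

\begin{theorem}[Informal; see Theorem~\ref{thm:tradeoff}]
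Assuming Almost-ETH, for every constant $0\le\alpha<1$, approximating $\gamma(T)$ to within a factor of $(\log N)^{\alpha}$ requires time $N^{(\log N)^{1-\alpha-o(1)}}$.
\end{theorem}

This matches~\eqref{eq:upper} up to the $o(1)$ term, for every $\alpha$. The reduction here is deterministic.

\subsection*{Organization of the Paper}

Section~\ref{sec:prelim} fixes our conventions and lists the known results that we use. Section~\ref{sec:hard} gives the reduction from $k$-{\sc Clique}, and Section~\ref{sec:alg} proves the converse direction of Theorem~\ref{thm:intro-equiv}. The running time lower bounds are proved in Section~\ref{sec:tradeoff}. Section~\ref{sec:open} lists some remaining questions.

\section{Preliminaries and Notations}\label{sec:prelim}

\subsection{Miscellaneous}

We write $[n]$ for $\{1,\dots,n\}$, $\log$ for the binary logarithm and $\ln$ for the natural one. Graphs have no loops. A \emph{set system} $(U,\cS)$ consists of a set $U$ of elements and an indexed family $\cS$ of subsets of $U$. A \emph{cover} is a subfamily whose union is $U$. Randomized algorithms may sample uniformly from any range $[n]$, and must be correct with probability at least $2/3$.

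\subsection{Complexity Assumptions}

A \emph{randomized fixed-parameter algorithm} for $k$-{\sc Clique} decides whether an $n$-vertex graph has a clique of size $k$ in time $f(k)n^{O(1)}$, where $f$ is computable. Since $k$-{\sc Clique} is W[1]-complete, the absence of such an algorithm is the randomized form of the assumption $\mathrm{FPT}\ne\mathrm{W[1]}$.

To match the computability of $f$, we read little-$o$ in its effective sense when it describes an approximation ratio, as is customary in parameterized complexity~\cite{FG06}. That is, $\rho(N)=o(\log N)$ means that there is a computable function $N_0$ such that $\rho(N)\le(\log N)/K$ for all positive integers $K$ and all $N\ge N_0(K)$.

The following hypothesis is used only in Section~\ref{sec:tradeoff}.

\begin{conjecture}[Almost-ETH~\cite{Man26}]
For every $\delta>0$, no algorithm decides {\sc 3SAT} on $m$ clauses in time $2^{O(m^{1-\delta})}$.
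\end{conjecture}

\subsection{Some Known Results}

We need two known theorems, again only in Section~\ref{sec:tradeoff}. The first is Dinur's PCP Theorem, combined with the usual linear-size reduction to bounded occurrences.

\begin{theorem}[\cite{Din07,PY91}]\label{thm:pcp}
There are constants $\varepsilon_0>0$ and $\Delta$, and a polynomial-time algorithm that maps a 3CNF formula $\phi$ with $m$ clauses to a 3CNF formula $\psi$ on $n\le m\polylog m$ variables, such that the following holds.
\begin{itemize}
\item (Bounded Occurrence) Every variable of $\psi$ occurs in at least one and at most $\Delta$ clauses.
\item (Completeness) If $\phi$ is satisfiable, then so is $\psi$.
\item (Soundness) If $\phi$ is unsatisfiable, then every assignment violates at least an $\varepsilon_0$ fraction of the clauses of $\psi$.
\end{itemize}
\end{theorem}

The second is an explicit version of the bound of Erd\H{o}s. For a prime $p\equiv3\pmod4$, the \emph{Paley tournament} has vertex set $\mathbb{Z}_p$, and $u$ beats $v$ if $u-v$ is a nonzero square.

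\begin{theorem}[\cite{GS71}]\label{thm:paley}
If $p>h^2\,2^{2h-2}$, then the Paley tournament on $p$ vertices has no dominating set of size at most $h$.
\end{theorem}

A suitable prime $p=2^{O(h)}$ exists by the prime number theorem for arithmetic progressions, and it can be found by exhaustive search in time $2^{O(h)}$.

\section{Optimality of the Greedy Algorithm}\label{sec:hard}

In this section, we prove our main hardness result, whose formal statement is as follows.

\begin{theorem}\label{thm:reduction}
There are a constant $n_0$ and a randomized polynomial-time algorithm that, given a graph $G$ on $n\ge n_0$ vertices and an integer $3\le k\le(\log n)^{1/3}$, outputs a tournament $T$ on $N=n^5$ vertices with the following properties.
\begin{itemize}
\item (Completeness) If $G$ has a $k$-clique, then $\gamma(T)\le100k^7$ with probability at least $0.9$.
\item (Soundness) If $G$ has no $k$-clique, then $\gamma(T)>\log N-2\log\log N-1$ with probability at least $0.9$.
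\end{itemize}
\end{theorem}

Throughout the section, $n$ is sufficiently large, $3\le k\le(\log n)^{1/3}$, and
\[
D=16k^2,\qquad g=2D^2.
\]
We call a graph \emph{locally sparse} if each of its nonempty subgraphs on at most $15\log n$ vertices has a vertex of degree less than $D$. The first step is to make the input locally sparse.

\begin{lemma}\label{lem:sparse}
There is a randomized polynomial-time algorithm that maps $G$ to a disjoint union $G'$ of $n$ spanning subgraphs of $G$ such that, with probability at least $0.95$, the graph $G'$ is locally sparse, and $G'$ has a $k$-clique if and only if $G$ has one.
\end{lemma}

{\bf Proof Idea.} Keep each edge with probability about $n^{-1/k^2}$. A given $k$-clique survives with probability at least $n^{-1/2}$, so it is likely to survive in one of $n$ independent trials. On the other hand, a first-moment calculation shows that no small subgraph of average degree $D$ survives.

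Next, we define the certificates of clique-freeness. Searching for a clique among the out-neighbors of a vertex in a sparse orientation goes back to Chiba and Nishizeki~\cite{CN85}. Recording the local structure of a graph in labels of bounded size is the idea behind the bounded clique-free homomorphic images of H\"aggkvist and Hell~\cite{HH93}.

\begin{definition}[Labeling]\label{def:labeling}
A \emph{labeling} $\chi$ of $G'$ assigns
\begin{itemize}
\item to every edge, an orientation and a \emph{port} in $[D]$, and
\item to every vertex $v$, a graph $\Lambda_v$ on vertex set $[D]$ that has no $(k-1)$-clique.
\end{itemize}
A triangle of $G'$ \emph{obeys} $\chi$ if it has a vertex $v$ such that both of its edges at $v$ are oriented away from $v$, and the ports of these two edges are adjacent in $\Lambda_v$. Otherwise, the triangle \emph{violates} $\chi$.

In a \emph{random labeling}, all labels are independent. Orientations and ports are uniform. To choose $\Lambda_v$, we sample a uniformly random graph on $[D]$, and replace it by the edgeless graph if it has a $(k-1)$-clique.
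\end{definition}

The last test takes time $D^{O(k)}\le n^{O(1)}$, so a random labeling can be sampled in polynomial time.

\begin{lemma}\label{lem:violate}
For every labeling $\chi$, every $k$-clique of $G'$ contains a triangle that violates $\chi$.
\end{lemma}

{\bf Proof Idea.} Otherwise the clique is oriented transitively, and the ports at its source $v$ form a $(k-1)$-clique in $\Lambda_v$.

\begin{lemma}\label{lem:obey}
Suppose that $G'$ is locally sparse and has no $k$-clique. For any $a\le5\log n$ triangles of $G'$, the probability that all of them obey a random labeling is at least $2^{-ga}$.
\end{lemma}

{\bf Proof Idea.} The union of the triangles has an acyclic orientation with out-degrees less than $D$. Its true local structure gives labels that all the triangles obey, and these labels take at most $g$ bits per triangle.

We first derive the theorem from the three lemmas. The proofs of the lemmas appear in Subsections~\ref{sub:sparse} and~\ref{sub:label}.

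\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Apply Lemma~\ref{lem:sparse} to obtain $G'$. The vertices of $T$ are
\begin{itemize}
\item a special vertex $z$,
\item the set $X$ of all pairs $(t,c)$, where $t$ is a triangle of $G'$ and $c\in[g]$, and
\item a set $W$ of $N-|X|-1$ further vertices.
\end{itemize}
Note that $|X|\le gn^4\le N/4$. For each $w\in W$, independently choose a random labeling $\chi_w$ and a uniform index $c_w\in[g]$. The arcs are as follows.
\begin{itemize}
\item The vertex $z$ beats every vertex of $X$, and every vertex of $W$ beats $z$.
\item A vertex $(t,c)\in X$ beats $w\in W$ if $c=c_w$ and $t$ violates $\chi_w$. Otherwise, $w$ beats $(t,c)$.
\item The arcs inside $W$ are oriented independently and uniformly at random. The arcs inside $X$ are oriented arbitrarily.
\end{itemize}
This takes polynomial time. From now on, fix a graph $G'$ that satisfies the conclusion of Lemma~\ref{lem:sparse}.

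{\bf Completeness.} Let $Q$ be a $k$-clique of $G'$. Let $S$ consist of $z$ and all pairs $(t,c)$ with $t\subseteq Q$ and $c\in[g]$. The vertex $z$ dominates itself and $X$. For each $w\in W$, Lemma~\ref{lem:violate} gives a triangle $t\subseteq Q$ that violates $\chi_w$, and then $(t,c_w)\in S$ beats $w$. Hence
\[
\gamma(T)\le g\binom k3+1\le\frac{512}{6}k^7+1\le100k^7.
\]

{\bf Soundness.} Suppose that $G'$ has no $k$-clique, and let $s=\lfloor\log N-2\log\log N-1\rfloor$. The vertex set of $T$ is determined by $G'$, so we may fix a set $S$ of $s$ vertices before the arcs are sampled. Let $b=|S\cap W|$. For $c\in[g]$, let $a_c$ be the number of triangles $t$ with $(t,c)\in S$. Each $a_c$ is at most $s\le5\log n$.

Consider a vertex $w\in W\setminus S$. It is not dominated by $S$ exactly when it beats all of $S\cap W$, and every triangle $t$ with $(t,c_w)\in S$ obeys $\chi_w$. These two events are independent. Thus,
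\begin{align*}
\Pr[S\text{ does not dominate }w]
&\ge2^{-b}\cdot\frac1g\sum_{c\in[g]}2^{-ga_c}&&\text{(Lemma~\ref{lem:obey})}\\
&\ge2^{-b}\cdot2^{-\sum_ca_c}&&\text{(A.M.-G.M. inequality)}\\
&\ge2^{-s}.
\end{align*}
This event depends only on $\chi_w$, on $c_w$, and on the arcs between $w$ and $S\cap W$. The events for different $w\in W\setminus S$ are therefore mutually independent. Since $|W\setminus S|\ge N/2$ and $2^s\le N/(2\log^2N)$, we get
\[
\Pr[S\text{ is a dominating set}]\le\exp(-2^{-s}N/2)\le\exp(-\log^2N).
\]
There are at most $N^s\le2^{\log^2N}$ choices of $S$, and every superset of a dominating set is dominating. Hence $\Pr[\gamma(T)\le s]\le(2/e)^{\log^2N}\le0.05$. Adding the failure probability of Lemma~\ref{lem:sparse} completes the proof.
\end{proof}

The next corollary contains Theorem~\ref{thm:intro-gap} and one direction of Theorem~\ref{thm:intro-equiv}.

\begin{corollary}\label{cor:hard}
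If either of the following exists, then $k$-{\sc Clique} has a randomized fixed-parameter algorithm.
\begin{enumerate}
\item A randomized algorithm that, given $T$ and an integer $\kappa\le\frac12\log N$, distinguishes $\gamma(T)\le\kappa$ from $\gamma(T)>\log N-2\log\log N-1$ in time $F(\kappa)N^{O(1)}$, where $F$ is computable and $N$ is sufficiently large.
\item A randomized polynomial-time algorithm that approximates $\gamma(T)$ to within a factor of $\rho(N)=o(\log N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By repetition, we may assume that the given algorithm errs with probability at most $0.1$. Let $(G,k)$ be an instance of $k$-{\sc Clique} with $k\ge3$, and let $\kappa=100k^7$ and $N=n^5$. If $n$ exceeds a suitable computable function of $k$, then Theorem~\ref{thm:reduction} applies and
\[
\kappa\le\tfrac12\log N\le\log N-2\log\log N-1.
\]
In the second case, we may further ensure that $\rho(N)\kappa\le\frac12\log N$. The given algorithm then separates the two outcomes of Theorem~\ref{thm:reduction}, and so decides the instance with probability at least $0.8$. For smaller $n$, exhaustive search takes time bounded by a computable function of $k$.
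\end{proof}

\subsection{Making the Graph Locally Sparse}\label{sub:sparse}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $p=2^{-\lfloor(\log n)/k^2\rfloor}$, so that $n^{-1/k^2}\le p\le2n^{-1/k^2}$. Take $n$ disjoint copies of $G$, and keep each edge of each copy independently with probability $p$. The result is $G'$.

If $G$ has no $k$-clique, then neither does $G'$. A fixed $k$-clique of $G$ survives in a given copy with probability $p^{\binom k2}\ge n^{-1/2}$. The probability that it survives in no copy is therefore at most $e^{-\sqrt n}$.

It remains to check local sparsity. Let $L=15\log n$. Since $k\le(\log n)^{1/3}$, we have $n^{1/(2k^2)}\ge2^{(\log n)^{1/3}/2}\ge2L^2$ for large $n$. Hence $L^2p\le n^{-1/(2k^2)}$. Fix a copy and an integer $1\le j\le L$. The probability that some $j$ vertices of this copy span at least $8k^2j$ surviving edges is at most
\[
n^j\,(j^2p)^{8k^2j}\le n^j\cdot n^{-4j}=n^{-3j}.
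\]
Summing over $j$ and over the $n$ copies gives at most $2n^{-2}$. Suppose that none of these events occurs. Since there are no edges between different copies, every set of $1\le j\le L$ vertices of $G'$ then spans fewer than $8k^2j$ edges. Every subgraph on such a set has average degree less than $16k^2=D$, so $G'$ is locally sparse. Finally, $e^{-\sqrt n}+2n^{-2}\le0.05$ for large $n$.
\end{proof}

\subsection{Properties of Labelings}\label{sub:label}

\begin{proof}[Proof of Lemma~\ref{lem:violate}]
Suppose that all triangles of a $k$-clique $Q$ obey $\chi$. None of them is a directed cycle, so the orientation of $Q$ is transitive. Let $v$ be its source. For any two other vertices $x,y\in Q$, the only vertex of the triangle $\{v,x,y\}$ with two outgoing edges in this triangle is $v$. Hence the ports of $vx$ and $vy$ are adjacent in $\Lambda_v$, and in particular they are distinct. The ports of the $k-1$ edges of $Q$ at $v$ thus form a $(k-1)$-clique of $\Lambda_v$, which contradicts Definition~\ref{def:labeling}.
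\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:obey}]
Let $H$ be the union of the $a$ triangles. It has at most $3a\le15\log n$ vertices and at most $3a$ edges. By local sparsity, we can delete the vertices of $H$ one at a time, so that each has fewer than $D$ remaining neighbors when it is deleted. Orient every edge away from the endpoint that is deleted first.

For each vertex $v$ of $H$, give its outgoing edges distinct ports in $[D]$. Let $\Lambda_v$ join two ports exactly when they belong to outgoing edges $vx$ and $vy$ such that $xy$ is an edge of $H$. As $k-1\ge2$, a $(k-1)$-clique of $\Lambda_v$ would use only assigned ports. It would thus give $k-1$ pairwise adjacent neighbors of $v$, and hence a $k$-clique of $G'$. So $\Lambda_v$ is a valid label.

The orientation is acyclic, so each of the $a$ triangles has a source $v$. Its other two vertices are adjacent out-neighbors of $v$. Therefore, all $a$ triangles obey every labeling that agrees with these labels on $H$.

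A random labeling gives a vertex any prescribed valid label with probability at least $2^{-D^2/2}$. It gives an edge any prescribed label with probability $1/(2D)$. The probability of agreement on $H$ is thus at least
\[
\left(\frac{2^{-D^2/2}}{2D}\right)^{3a}\ge2^{-2D^2a}=2^{-ga},
\]
where we used $3\log(2D)\le D^2/2$.
\end{proof}

\section{Sublogarithmic Approximation from a Clique Algorithm}\label{sec:alg}

We now prove the other direction of Theorem~\ref{thm:intro-equiv}.

\begin{theorem}\label{thm:alg}
If $k$-{\sc Clique} has a randomized fixed-parameter algorithm, then there is a randomized polynomial-time algorithm that finds a dominating set of size $o(\log N)\cdot\gamma(T)$ in every $N$-vertex tournament $T$.
\end{theorem}

The greedy algorithm is already good enough when $\gamma(T)$ is large. When $\gamma(T)\le k$, we repeatedly look for $k$ vertices that dominate all but a $2^{-k^2}$ fraction of what remains. By the usual Occam argument~\cite{BEHW87}, it is enough to dominate a random sample of logarithmic size, and this task reduces to finding a clique. Shrinking the universe and then encoding the coverage problem by binary constraints is also the approach taken by Karthik, Lee and Manurangsi~\cite{KLeM24} for maximum coverage.

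\subsection{Dominating a Small Sample}

\begin{lemma}\label{lem:to-clique}
Let $T$ be a tournament on $N\ge2^k$ vertices, let $r$ be a positive integer, and let $Z$ be a set of at most $r\log N$ vertices. In time $\poly(N,k,r)$, we can construct an integer $k'\le k+2kr$ and a graph on at most $k'N$ vertices, which has a $k'$-clique if and only if some set of at most $k$ vertices of $T$ dominates all of $Z$. Such a set can be read off any $k'$-clique.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor(\log N)/k\rfloor\ge(\log N)/(2k)$. Split $Z$ into $q\le2kr$ parts $Z_1,\dots,Z_q$, each of size at most $\ell$, and let $k'=k+q$. The graph has $k'$ classes of vertices, each of which is an independent set.
\begin{itemize}
\item For $i\in[k]$, the class $A_i$ has one vertex for each vertex $v$ of $T$.
\item For $j\in[q]$, the class $B_j$ has one vertex for each function $\pi:Z_j\to[k]$. There are at most $k^\ell\le2^{k\ell}\le N$ of these.
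\end{itemize}
Join every two distinct classes $A_i,A_{i'}$ completely, and likewise every two distinct classes $B_j,B_{j'}$. Join $v\in A_i$ to $\pi\in B_j$ if $v$ dominates every vertex of $\pi^{-1}(i)$.

A $k'$-clique has one vertex in each class, and its vertices $v_1\in A_1,\dots,v_k\in A_k$ together dominate every $Z_j$. Conversely, suppose that $v_1,\dots,v_k$, which need not be distinct, dominate all of $Z$. Mapping each vertex of $Z$ to the index of some $v_i$ that dominates it gives functions $\pi_1,\dots,\pi_q$ that complete a $k'$-clique.
\end{proof}

\subsection{Approximation Guarantee for the Algorithm}

\begin{lemma}\label{lem:rounds}
Suppose that $k$-{\sc Clique} has a randomized fixed-parameter algorithm. Then there are a computable function $F$ and a randomized algorithm that, given $k\ge2$ and a tournament $T$ on $N\ge2^{k^2}$ vertices, runs in time $F(k)N^{O(1)}$. If $\gamma(T)\le k$, then with probability at least $2/3$ it finds a dominating set of size at most $(\log N)/k+k$.
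\end{lemma}

\begin{proof}
Let $R=2^{k^2}$. Start with $S=\emptyset$, and perform at most $J=\lfloor(\log N)/k^2\rfloor+1$ rounds of the following procedure.
\begin{enumerate}
\item Let $Y$ be the set of vertices not dominated by $S$. If $Y$ is empty, stop.
\item Draw $\lceil R(k+2)\ln N\rceil$ independent uniform samples from $Y$, and let $Z$ be the set of these samples.
\item Use Lemma~\ref{lem:to-clique} with $r=R(k+2)$, and the clique algorithm, to find at most $k$ vertices of $T$ that dominate all of $Z$. Add them to $S$. If the search fails, stop.
\end{enumerate}
By self-reduction and repetition, the clique algorithm can be made to find a clique, when one exists, with probability at least $1-N^{-2}$. The size of the clique is bounded by a computable function of $k$, so the running time is as claimed.

Suppose that $\gamma(T)\le k$, so that the clique in Step~3 always exists. Consider one round. A fixed $k$-tuple of vertices that leaves more than $|Y|/R$ vertices of $Y$ undominated dominates all of $Z$ with probability at most
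\[
(1-1/R)^{R(k+2)\ln N}\le N^{-k-2}.
\]
There are $N^k$ tuples. Hence, with probability at least $1-2N^{-2}$, the round shrinks $Y$ by a factor of at least $R$. With probability at least $1-2J/N^2\ge2/3$, this happens in every round. Since $R^J>N$, the final set $S$ is then dominating, and $|S|\le kJ\le(\log N)/k+k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $F$ be as in Lemma~\ref{lem:rounds}, and fix a machine that computes it. Let $k=k(N)$ be the largest integer $2\le k\le\sqrt{\log N}$ on which this machine halts within $N$ steps with a value $F(k)\le N$. Such an integer exists for all but finitely many $N$, and those are handled by exhaustive search. The function $k(N)$ is nondecreasing, unbounded and computable in time $\poly(N)$.

Run the algorithm of Lemma~\ref{lem:rounds} with this $k$, and also run the greedy algorithm. Output the smallest dominating set found. This takes polynomial time. If $\gamma(T)>k$, the greedy solution has ratio at most $\log(N+1)/k$. If $\gamma(T)\le k$, then with probability at least $2/3$ the output has size at most $(\log N)/k+k$. In both cases, the ratio is at most $2(\log N)/k(N)=o(\log N)$.
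\end{proof}

\section{Running Time Lower Bounds}\label{sec:tradeoff}

In this section, we show that~\eqref{eq:upper} is nearly optimal for every ratio that is a fixed power of $\log N$.

\begin{theorem}\label{thm:tradeoff}
Assume Almost-ETH, and let $\alpha\ge0$ and $\eta>0$ be constants with $\alpha+\eta<1$. Then no algorithm approximates $\gamma(T)$ to within a factor of $O((\log N)^\alpha)$ in time $N^{O((\log N)^{1-\alpha-\eta})}$.
\end{theorem}

The reduction goes through {\sc Set Cover}. Its two steps are stated below.

\begin{lemma}\label{lem:setcover}
Let $\psi$ be a formula on $n$ variables produced by Theorem~\ref{thm:pcp}. Let $2\le k\le\sqrt n$ be an integer and $h=\lceil n/k\rceil$. In time $2^{O(h\log^2n)}$, we can construct a set system with the following properties.
\begin{itemize}
\item (Completeness) If $\psi$ is satisfiable, then there is a cover of size $k$.
\item (Soundness) If $\psi$ is unsatisfiable, then there is no cover of size at most $h$.
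\end{itemize}
\end{lemma}

{\bf Proof Idea.} As in the distributed PCP approach~\cite{ARW17,KLM19}, we split the variables into $k$ blocks, and the sets are assignments to single blocks. Any $h$ sets can be assembled into at most $h^k$ full assignments, and $O(k\log h)$ random clauses reject all of these. On average, such clauses read only $O(\log h)$ variables of a block. The relevant bits of all $h$ sets are therefore few enough to be written into the name of a single element.

\begin{lemma}\label{lem:gadget}
Given a set system $(U,\cS)$ and an integer $h$, we can construct, in time $\poly(|U|,|\cS|,2^h)$, a tournament $T$ with the following properties. If there is a cover of size $k$, then $\gamma(T)\le k+1$. If there is no cover of size at most $h$, then $\gamma(T)>h$.
\end{lemma}

{\bf Proof Idea.} This is the standard gadget from the exact hardness proofs~\cite{MV88,DF95}. Copies of the universe are arranged according to a tournament with no small dominating set, so that they cannot be dominated from within.

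These two lemmas imply the theorem for a suitable choice of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Suppose that such an algorithm exists. Given a formula with $m$ clauses, apply Theorem~\ref{thm:pcp} to obtain $\psi$ on $n\le m\polylog m$ variables. We may assume that $n$ is large. Let $\theta=1-\alpha-\eta/2\in(0,1)$ and $k=\lceil n^{\theta/(1+\theta)}\rceil$. Then $2\le k\le\sqrt n$, and $h=\lceil n/k\rceil$ satisfies
\[
k=\Theta(h^\theta),\qquad n=\Theta(h^{1+\theta}).
\]
Lemmas~\ref{lem:setcover} and~\ref{lem:gadget} give a tournament $T$ with $\log N=O(h\log^2n)$, such that $\gamma(T)\le k+1$ if the formula is satisfiable and $\gamma(T)>h$ otherwise. For large $n$,
\[
(k+1)\cdot O((\log N)^\alpha)=O(h^{1-\eta/2}\log^2n)<h,
\]
so the algorithm distinguishes the two cases. The logarithm of the total running time is
\[
O(h\log^2n)+O((\log N)^{2-\alpha-\eta})\le h^{1+\theta-\eta/2}\polylog n\le O(m^{1-\delta})
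\]
for some constant $\delta>0$. This contradicts Almost-ETH.
\end{proof}

\subsection{From {\sc 3SAT} to {\sc Set Cover}}

\begin{proof}[Proof of Lemma~\ref{lem:setcover}]
Let $M$ be the number of clauses of $\psi$, so that $n/3\le M\le\Delta n$. Partition the variables into blocks $V_1,\dots,V_k$, each of size at most $h$. Note that $k\le h\le2n/k$. Let
\[
R=\left\lceil\frac{k\ln h+2}{\varepsilon_0}\right\rceil=O(k\log n),
\qquad
B=\left\lceil\frac{12\Delta hR}{k}\right\rceil=O(h\log n).
\]
For a sequence $C$ of $R$ clauses, let $V_i(C)$ be the set of variables of $V_i$ that occur in $C$.

An \emph{element} is a pair $(C,P)$, where $C$ is a sequence of $R$ clauses and $P$ is a list of at most $h$ pairs $(i,\tau)$, with $i\in[k]$ and $\tau\in\{0,1\}^{V_i(C)}$, such that
\begin{enumerate}
\item the strings $\tau$ in $P$ have total length at most $B$, and
\item no assignment $x$ that satisfies all clauses of $C$ has $(i,x|_{V_i(C)})\in P$ for every $i\in[k]$.
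\end{enumerate}
There is one \emph{set} for each pair $(i,\sigma)$ with $i\in[k]$ and $\sigma\in\{0,1\}^{V_i}$. It contains the element $(C,P)$ if and only if $(i,\sigma|_{V_i(C)})\notin P$.

There are at most $k2^h$ sets. The number of pairs $(C,P)$ that meet the first condition is at most $M^R(k+1)^h2^B=2^{O(h\log^2n)}$. The second condition can be checked by trying the at most $2^{3R}$ assignments to the variables of $C$. This gives the claimed running time.

{\bf Completeness.} Let $x$ satisfy $\psi$. By the second condition, every element $(C,P)$ has an index $i$ with $(i,x|_{V_i(C)})\notin P$. Hence the $k$ sets $(i,x|_{V_i})$ form a cover.

{\bf Soundness.} Suppose that $\psi$ is unsatisfiable, and let $\cL$ be a family of at most $h$ sets. Call an assignment $x$ \emph{assembled} if $(i,x|_{V_i})\in\cL$ for every $i\in[k]$. There are at most $h^k$ assembled assignments. Choose the clauses of $C$ independently and uniformly. By Theorem~\ref{thm:pcp}, the probability that some assembled assignment satisfies all of $C$ is at most
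\[
h^k(1-\varepsilon_0)^R\le e^{-2}.
\]
A fixed variable occurs in $C$ with probability at most $\Delta R/M$. Thus $\E|V_i(C)|\le h\Delta R/M\le6\Delta R/k$ for every $i$. By Markov's inequality,
\[
\Pr\Big[\sum_{(i,\sigma)\in\cL}|V_i(C)|>B\Big]\le\frac12.
\]
Since $e^{-2}+1/2<1$, we can fix a sequence $C$ for which neither event occurs. Let $P$ be the list of the pairs $(i,\sigma|_{V_i(C)})$ for $(i,\sigma)\in\cL$.

The pair $(C,P)$ meets the first condition. Suppose that it fails the second, as witnessed by an assignment $x$. For each $i$, pick $(i,\sigma_i)\in\cL$ such that $\sigma_i$ agrees with $x$ on $V_i(C)$. Then $\sigma_1,\dots,\sigma_k$ form an assembled assignment that agrees with $x$ on every variable of $C$. It therefore satisfies all of $C$, contrary to the choice of $C$. Hence $(C,P)$ is an element, and by the definition of $P$ it lies in no set of $\cL$.
\end{proof}

\subsection{From {\sc Set Cover} to Tournaments}

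\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
By Theorem~\ref{thm:paley}, we can construct a tournament $W$ on $2^{O(h)}$ vertices with $\gamma(W)>h$. The vertices of $T$ are a special vertex $z$, the members of $\cS$, and the pairs $(u,w)\in U\times W$. The vertex $z$ beats every member of $\cS$ and is beaten by every pair. A set $A\in\cS$ beats $(u,w)$ if and only if $u\in A$. For $w\ne w'$, the pair $(u,w)$ beats $(u',w')$ if and only if $w$ beats $w'$ in $W$. All remaining arcs are arbitrary.

A cover together with $z$ is a dominating set, which proves the first claim. For the second, suppose that there is no cover of size at most $h$, and let $S$ be a set of at most $h$ vertices of $T$. Some element $u$ lies in no member of $S\cap\cS$. Let $W'$ be the set of second coordinates of the pairs in $S$. Since $|W'|\le h$, some vertex $w$ of $W$ lies outside $W'$ and beats every member of $W'$. Then $(u,w)$ is not dominated by $S$.
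\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

We have shown that the best randomized polynomial-time approximation ratio for {\sc Tournament Dominating Set} has order $\log N$ precisely when $k$-{\sc Clique} has no randomized fixed-parameter algorithm. Under Almost-ETH, we have also shown that combining exhaustive search with the greedy algorithm is nearly optimal at every ratio $(\log N)^\alpha$. The following questions are not answered by our proofs.

\begin{itemize}
\item {\em Can the equivalence be derandomized?} Both directions of Theorem~\ref{thm:intro-equiv} use randomness, so we do not obtain it for the deterministic assumption $\mathrm{FPT}\ne\mathrm{W[1]}$. Following our proof would require, among other things, an explicit version of Lemma~\ref{lem:sparse} and a deterministic replacement for the sample in Lemma~\ref{lem:rounds}.

\item {\em What is the exponent of the running time at ratio $\varepsilon\log N$?} The upper bound~\eqref{eq:upper} is $N^{O(1/\varepsilon)}$. Theorem~\ref{thm:reduction} increases the parameter from $k$ to $O(k^7)$. Even if $k$-{\sc Clique} requires randomized time $n^{\Omega(k)}$, it therefore gives only a lower bound of $N^{\Omega(\varepsilon^{-1/7})}$.

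\item {\em Is constant-factor approximation as hard as the exact problem?} The exact problem is LOGSNP-complete~\cite{PY96}. We do not know whether a $1.01$-approximation is LOGSNP-hard under polynomial-time reductions.
\end{itemize}

\end{document}
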